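\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\co}{co}
\newcommand{\coh}{{\rm H}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\x}{\mathbf x}

\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}

\title[Deformations of Frobenius kernels]
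{Frobenius kernels, small quantum groups, and universal deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to twist, the quasi-bialgebra deformations of the
distribution algebra of the $r$th Frobenius kernel of a simple algebraic
group in characteristic $p\geq h+5$ ($p\geq 17$ in type $G_2$), where $h$
is the Coxeter number. The base is any complete Noetherian local ring,
of equal or mixed characteristic. We show that the universal deformation
ring is $W[\zeta+\zeta^{-1}]$, where $W$ is the ring of Witt vectors and
$\zeta$ is a primitive $p^r$th root of unity. It follows that every lift to
characteristic zero is, after adjoining $\zeta$, a twist of one of Lusztig's
small quantum groups. We also show that the small quantum group over
$W[\zeta]$ is the universal quasitriangular deformation.
\end{abstract}

\maketitle

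\section{Introduction}

Lusztig \cite{L1,L2} showed that the small quantum group at a primitive
$p$th root of unity has an integral form whose reduction modulo $p$ is a
restricted enveloping algebra. It is thus a lift to characteristic zero of
the first Frobenius kernel of a simple algebraic group $G$. This leaves open
whether there are other lifts, and why a root of unity should appear at all.
We answer these questions for all Frobenius kernels $G_r$, provided that $p$
is at least $h+5$ (and at least $17$ in type $G_2$). Our main result,
Theorem \ref{main}, states that the deformations of the distribution algebra
$\Dist(G_r)$ as a quasi-bialgebra, taken up to twist, are represented by the
ring $W[\zeta+\zeta^{-1}]$. Here $W$ is the ring of Witt vectors and $\zeta$
has order $p^r$.

As applications, we find in Corollary \ref{lifts} all discrete valuation
rings over which $\Dist(G_r)$ lifts, and all lifts over each of them. Once
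$\zeta$ is adjoined, every lift is a twist of a small quantum group at a root
of unity of order exactly $p^r$. In particular, for $r\geq 2$ there is no lift
of $G_r$ with quantum parameter of order $p$. In equal characteristic there
are nontrivial infinitesimal deformations, but every deformation over a
reduced base is a twist (Corollary \ref{equal}). Theorem \ref{braided}
characterizes the small quantum group over $W[\zeta]$ as the universal
quasitriangular deformation of $\Dist(G_r)$.

The existing general theory of lifting concerns the semisimple case. Etingof
and Gelaki \cite{EG} proved that a semisimple and cosemisimple Hopf algebra
lifts uniquely to $W$, using \c{S}tefan's vanishing theorem \cite{St} for the
bialgebra cohomology of Gerstenhaber and Schack \cite{GS}. This was extended
to fusion categories of nonzero dimension by Etingof, Nikshych, and Ostrik
\cite{ENO}; see also \cite{E}. For some nonsemisimple tensor categories,
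particular lifts over cyclotomic rings were constructed by Benson, Etingof,
and Ostrik \cite{BEO} and by D\'ecoppet \cite{De}. In characteristic zero,
Drinfeld \cite{Dr} showed that the quasitriangular quasi-Hopf deformations of
the enveloping algebra of a simple Lie algebra depend, up to twist, on one
free parameter; see \cite{SS} for the cohomology involved. Our results are
analogs of his in which the parameter is no longer free. We know of no
earlier classification of the lifts of a Frobenius kernel, even for
$G=SL_2$ and $r=1$, nor of a printed statement of the problem in this form.

We do not compute the obstructions to deforming $\Dist(G_r)$ directly.
Instead we map a given deformation into the full quantum group. The
obstruction to doing so lies in a one-dimensional space (Lemma \ref{H3}),
found by a spectral sequence of the kind used by Friedlander and Negron
\cite{FN} for the Drinfeld double of $G_r$. It vanishes when the quantum
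parameter is chosen to match the dimension of the adjoint module
(Theorem \ref{compare}). The idea of recovering the parameter from a
dimension is familiar from the work of Kazhdan and Wenzl \cite{KW}.
The cyclotomic equation then follows from one product of divided powers
(Proposition \ref{cyclo}). We do not treat smaller primes, and we do not
determine which twists of the small quantum group are Hopf algebras.

\section{Definitions and Preliminary Results}

Let $k$ be an algebraically closed field of characteristic $p$, with ring of
Witt vectors $W$. Let $G$ be a simple, simply connected algebraic group over
$k$, with Lie algebra $\g$, Coxeter number $h$, and dual Coxeter number
$h^\vee$. We write $X$ and $Q$ for the weight and root lattices, $\theta$ for
the highest root, and $\rho$ for the half sum of the positive roots. Short
roots have $(\alpha,\alpha)=2$. We assume throughout that
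$$
p\geq h+5, \qquad\mbox{and}\qquad p\geq 17 \ \mbox{ in type } G_2 .
$$
Then $p$ is prime to $6$, to $|X/Q|$, to $h^\vee$, and to
$\dim\g=(h+1)\operatorname{rank}\g$. Fix $r\geq 1$, and put $\ell=p^r$ and
$$H=\Dist(G_r)=k[G_r]^* .$$
This is a cocommutative Hopf algebra of dimension $\ell^{\dim\g}$. For $r=1$
it is the restricted enveloping algebra of $\g$. We write
$\De(x)=x_1\ot x_2$, and $\De^j(x)=x_1\ot\cdots\ot x_j$.

A {\em coefficient ring} is a complete Noetherian local $W$-algebra
$(R,\m)$ with residue field $k$. A bar denotes reduction modulo $\m$.
A {\em small extension} is a map $R\to R/tR$, where $R$ is an Artinian
coefficient ring, $0\neq t\in\m$, and $\m t=0$. Every coefficient ring is the
limit of a tower of small extensions beginning at $k$. All modules over
deformations will be free of finite rank over $R$.

\subsection{Deformations and twists}\label{defs}
A {\em quasi-bialgebra} \cite{Dr} is an algebra with algebra maps $\De$ and
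$\ep$ and an invertible element $\Phi$ of its third tensor power, such that
$\ep$ is a counit for $\De$, applying $\ep$ to any factor of $\Phi$ gives
$1\ot 1$, and
\begin{eqnarray}
(1\ot\De)\De(x)\,\Phi&=&\Phi\,(\De\ot 1)\De(x),\label{qco}\\
(1\ot 1\ot\De)(\Phi)\,(\De\ot 1\ot 1)(\Phi)&=&
(1\ot\Phi)\,(1\ot\De\ot 1)(\Phi)\,(\Phi\ot 1).\label{pent}
\end{eqnarray}
Its modules form a monoidal category with associativity constraint $\Phi$.
A {\em deformation} of $H$ over $R$ is a quasi-bialgebra $\cH$, free of finite
rank over $R$, with an identification $\overline{\cH}=H$ under which
$\overline\Phi=1$. A {\em twist} is an element $J\in\cH\ot\cH$ with
$\overline J=1$ and $(\ep\ot 1)J=(1\ot\ep)J=1$. The deformation $\cH^J$ has
the same algebra structure as $\cH$, with
$$
\De^J=J\De(\cdot)J^{-1},\qquad
\Phi^J=(1\ot J)\,(1\ot\De)(J)\,\Phi\,(\De\ot 1)(J^{-1})\,(J^{-1}\ot 1).
$$
Twisting does not change the monoidal category of modules, up to equivalence.

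We will also map deformations into a completed quantum group, and it is
convenient to treat the two situations together. Let $O$ be either $k[G_r]$
or $k[G]$, and put $L_j=(O^{\ot j})^*$. In both cases $H\subseteq L_1$.
A {\em target} over $R$ is the dual $\cL$ of a coquasi-bialgebra $O_R$ that
is free over $R$ and reduces to the bialgebra $O$. That is, $\cL$ consists of
the convolution algebras $\cL_j=\Hom_R(O_R^{\ot j},R)$, the maps $\De$ and
$\ep$ dual to the product and unit of $O_R$, and an element $\Phi\in\cL_3$.
The axioms and the formulas for twisting are those above, with $\cL_j$ in
place of the $j$th tensor power. Modules for $\cL$ are comodules for $O_R$.
Since $O_R$ is free, each $\cL_j$ is complete, and for a small extension the
reduction map on $\cL_j$ is surjective with kernel $tL_j$.
When $O=k[G_r]$, a target is simply a deformation of $H$.

A {\em morphism} $\iota\colon\cH\to\cL$ is an $R$-algebra map $\cH\to\cL_1$
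that preserves $\ep$, $\De$, and $\Phi$, and reduces to the inclusion of $H$
in $L_1$. A morphism between two deformations is bijective. We call
deformations $\cH$ and $\cH'$ {\em equivalent} if there is a morphism
$\cH\to(\cH')^J$ for some twist $J$.

\begin{lemma}\label{homs}
Let $M$ and $N$ be modules for a deformation $\cH$, and assume that
$\Ext^1_H(\overline M,\overline N)=0$. Then $\Hom_{\cH}(M,N)$ is free over $R$
and its formation commutes with base change. In particular, an $H$-module
without self-extensions has at most one lift to $\cH$, up to isomorphism.
\end{lemma}

\begin{proof}
The Hochschild complex of $\cH$ with coefficients in $\Hom_R(M,N)$ consists of
free $R$-modules of finite rank, and its reduction is exact in degree one.
Hence the image of its first differential is a direct summand. The kernel of
that differential is $\Hom_{\cH}(M,N)$. For the last statement, lift the
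identity map.
\end{proof}

\subsection{Cohomology of Frobenius kernels}

\begin{lemma}\label{vanish}
Let $M$ be a $G$-module direct summand of $\g^{\ot j}$, where $j\leq 3$. Then
$M$ is semisimple, its simple summands have characters given by Weyl's
formula, and
$$\coh^i(G_r,M)=\coh^i(G_r,k)\ot M^G\qquad (i\geq 0).$$
Moreover $\coh^1(G_r,M)=0$.
\end{lemma}

\begin{proof}
Let $\alpha_0$ be the highest short root. Then
$\langle\theta,\alpha_0^\vee\rangle$ is $3$ in type $G_2$ and $2$ otherwise.
A dominant weight $\lambda$ of $M$ satisfies $\lambda\leq j\theta$, so
$$\langle\lambda+\rho,\alpha_0^\vee\rangle\leq
3\langle\theta,\alpha_0^\vee\rangle+h-1\leq p .$$
Thus $\lambda$ lies in the closure of the fundamental alcove, and the first
two assertions follow from \cite[II.5.6 and II.6.17]{J}.

The weight $\lambda$ is restricted. If $\coh^*(G_1,L(\lambda))\neq 0$, then
$\lambda=w\cdot 0+p\nu$ for some Weyl group element $w$ and some $\nu\in X$
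\cite[II.9.22]{J}. Since $\lambda\in Q$ and $p\nmid|X/Q|$, we have $\nu\in Q$.
The closed alcove is a fundamental domain for the affine Weyl group, so
$\lambda=0$. For $\lambda\neq 0$, the Lyndon--Hochschild--Serre spectral
sequence for $G_1\subseteq G_r$ now gives $\coh^*(G_r,L(\lambda))=0$.
Finally $\coh^1(G_1,k)=0$ because $\g=[\g,\g]$, and the same spectral sequence
gives $\coh^1(G_r,k)=0$ by induction on $r$.
\end{proof}

In particular $\g$ is a simple module. The Killing form $B$ takes the value
$4h^\vee\neq 0$ on the coroot of $\theta$ paired with itself, so it is
nondegenerate. Let $(\xi_i)$ and $(\xi^i)$ be dual bases, and put
$$
C=\sum_i\xi_i\ot\xi^i,\qquad
\gamma=\sum_{i,j}\xi_i\ot\xi_j\ot[\xi^i,\xi^j].
$$
The tensor $\gamma$ is invariant and alternating. The Casimir operator
$\sum\ad\xi_i\ad\xi^i$ is a scalar with trace $\dim\g$, so it is the identity.
Multiplicities in $\g^{\ot 2}$, $\Lambda^2\g$, and $\Lambda^3\g$ are as in
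characteristic zero, so Lemma \ref{vanish} gives
\begin{equation}\label{list}
\coh^*(G_r,\g)=\coh^*(G_r,\Lambda^2\g)=0,\quad
(\g\ot\g)^{G_r}=kC,\quad (\Lambda^3\g)^{G_r}=k\gamma .
\end{equation}

\subsection{Quantum groups over coefficient rings}\label{qg}
Let $O_v$ be Lusztig's quantized function algebra of $G$ over
$\mathbb Z[v^{\pm 1}]$. It is a Hopf algebra, it is free as a module, and it
specializes to $k[G]$ at $v=1$ \cite{L4}. For a coefficient ring $R$ and
$q\in 1+\m$, specializing $v$ to $q$ and dualizing gives a target $U_q$, with
$\Phi=1$. It contains the elements $K_i$ and the divided powers $E_i^{(n)}$ and
$F_i^{(n)}$. The latter reduce to the usual divided powers in
$\Dist(G)\subseteq k[G]^*$.

Let $\varphi_\ell$ be the $\ell$th cyclotomic polynomial, and let $\zeta$ be the
class of $v$ in the discrete valuation ring $W[\zeta]=W[v]/(\varphi_\ell)$.
We use two further results of Lusztig.
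\begin{itemize}
\item[(Q1)] If $\varphi_\ell(q)=0$, then there is a $U_q$-module on which
$E_i^{(n)}$ and $F_i^{(n)}$ act as zero for $0<n<\ell$, and whose reduction is
the Frobenius twist $\g^{(r)}$. It is the pullback of the adjoint module along
the quantum Frobenius homomorphism \cite[35.1.9]{L3}.
\item[(Q2)] Over the fraction field $K$ of $W[\zeta]$, the elements $E_i$,
$F_i$, $K_i$ of $U_\zeta$ generate a Hopf algebra $\uu_K$ of dimension at most
$\ell^{\dim\g}$, the {\em small quantum group} \cite[\S 8]{L2}.
\end{itemize}
For $r=1$ the next proposition is Lusztig's. We include an argument for all $r$.

\begin{prop}\label{small}
The Hopf algebra $\uu=\uu_K\cap U_\zeta$ is a deformation of $H$ over
$W[\zeta]$, and its inclusion in $U_\zeta$ is a morphism.
\end{prop}

\begin{proof}
Let $N$ be the annihilator of $\uu_K$ in $O_\zeta$. Since $\uu_K$ is spanned by
finitely many elements of $U_\zeta$, the quotient $O_\zeta/N$ is free of rank
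$\dim\uu_K$. It is a quotient Hopf algebra, with dual $\uu$. Its reduction is
the function algebra of a subgroup scheme $\Gamma\subseteq G$ of order at most
$\ell^{\dim\g}$.

For $n<\ell$, the elements $E_i^{(n)}$ and $F_i^{(n)}$ lie in $\uu$. Hence
$\Gamma$ contains the $r$th Frobenius kernels of the root subgroups for the
simple roots and their negatives. The corresponding root vectors generate $\g$,
so $G_1\subseteq\Gamma$. Repeating this argument for
$\Gamma/G_1\subseteq G/G_1$, we find that $G_r\subseteq\Gamma$. Comparing orders
gives $\Gamma=G_r$.
\end{proof}

If $\varphi_\ell(q)=0$ in $R$, we write $\uu_q$ for the base change of $\uu$
along $\zeta\mapsto q$.

\section{An Obstruction to Lifting Morphisms}

In this section $O$ is either $k[G_r]$ or $k[G]$, as in Section \ref{defs}.

\subsection{The bicomplex}
For $i\geq 0$ and $j\geq 1$, let $C^{i,j}$ be the space of normalized linear maps
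$f\colon H^{\ot i}\to L_j$. Thus $f$ vanishes when one of its arguments is $1$,
and its values are killed by applying $\ep$ to any factor. For
$\x=x^1\ot\cdots\ot x^i$, write $\widehat\x=x^1\cdots x^i$. The differentials
are those of Gerstenhaber and Schack:
\begin{eqnarray*}
(df)(x^0,\ldots,x^i)&=&\De^j(x^0)f(x^1,\ldots,x^i)
+\sum_{s=1}^{i}(-1)^sf(\ldots,x^{s-1}x^s,\ldots)\\
&&{}+(-1)^{i+1}f(x^0,\ldots,x^{i-1})\De^j(x^i),\\
(\partial f)(\x)&=&\widehat\x_1\ot f(\x_2)+\sum_{s=1}^j(-1)^s\De_sf(\x)
+(-1)^{j+1}f(\x_1)\ot\widehat\x_2 ,
\end{eqnarray*}
where $\De_s$ is $\De$ applied to the $s$th factor. They commute. We give
$\Tot C$ the differential $(-1)^{j+1}d+(-1)^j\partial$ on $C^{i,j}$. The terms
$C^{0,j}$ are retained in order to account for twists and associators, as in
\cite{SS}.

A triple $(a,b,c)\in C^{2,1}\oplus C^{1,2}\oplus C^{0,3}$ is a cocycle if
\begin{equation}\label{cocycle}
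da=0,\qquad \partial a+db=0,\qquad \partial b+dc=0,\qquad \partial c=0 .
\end{equation}
The coboundaries are the triples
\begin{equation}\label{cobound}
(df,\ -\partial f-dg,\ \partial g)\qquad (f\in C^{1,1},\ g\in C^{0,2}).
\end{equation}
Since $\gamma$ is invariant and its factors are primitive, $(0,0,\gamma)$ is a
cocycle.

\begin{lemma}\label{H3}
The space $\coh^3(\Tot C)$ is one-dimensional, spanned by the class of
$(0,0,\gamma)$. Every cocycle of the form $(a,b,0)$ is a coboundary.
\end{lemma}

\begin{proof}
Replace each cochain $f$ by $\x\mapsto f(\x_1)\De^j(S(\widehat\x_2))$, where $S$
is the antipode of $H$. Since $H$ is cocommutative, this is an isomorphism of
bicomplexes onto $C^i(H,L_j^+)$. Here $L_\bullet^+$ is the normalized complex
computing $\Ext^*_O(k,k)$, on which $G_r$ acts by conjugation, and $C^i(H,-)$ is
the normalized standard complex computing $\coh^*(G_r,-)$. We obtain a spectral
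sequence
$$
E_2^{i,j}=\coh^i(G_r,\Ext^j_O(k,k))\ \Longrightarrow\ \coh^{i+j}(\Tot C)
\qquad(i\geq 0,\ j\geq 1).
$$

If $O=k[G]$, then $\Ext^j_O(k,k)=\Lambda^j\g$ because $G$ is smooth.
If $O=k[G_r]$, then $O$ is a tensor product of algebras $k[y]/(y^\ell)$.
Its Ext algebra is therefore $\Lambda\g$ tensored with a polynomial algebra on
generators of degree two. The quotient $\Ext^2_O(k,k)/\Lambda^2\g$ is dual to
the space of minimal relations, and so is $\g^{(r)}$. Thus there are exact
sequences of $G_r$-modules
\begin{gather*}
0\to\Lambda^2\g\to\Ext^2_O(k,k)\to\g^{(r)}\to 0,\\
0\to\Lambda^3\g\to\Ext^3_O(k,k)\to\g\ot\g^{(r)}\to 0,
\end{gather*}
in which $G_r$ acts trivially on $\g^{(r)}$ (cf.\ \cite{FN}).

In both cases, (\ref{list}) and the vanishing of $\coh^1(G_r,k)$ give
$E_2^{2,1}=E_2^{1,2}=0$ and $E_2^{0,3}=(\Lambda^3\g)^{G_r}$. So the edge map,
which sends $(a,b,c)$ to the class of $c$ in $\Ext^3_O(k,k)$, embeds
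$\coh^3(\Tot C)$ in a one-dimensional space. The class of $\gamma$ is nonzero
because $p>3$.
\end{proof}

\subsection{Lifting along a small extension}

\begin{prop}\label{step}
Let $R\to R/tR$ be a small extension, and let $\cH$ be a deformation and $\cL$ a
target over $R$. Suppose that over $R/tR$ we are given a twist $J_0$ and a
morphism $\iota_0\colon\cH\to\cL^{J_0}$. Then these lift to a twist $J$ and an
algebra map $\iota\colon\cH\to\cL^J$ that preserves $\ep$ and $\De$, and
satisfies
\begin{equation}\label{almost}
\Phi_{\cL^J}=\iota^{\ot 3}(\Phi_{\cH})+t\lambda\gamma
\end{equation}
for some $\lambda\in k$.
\end{prop}

\begin{proof}
Lift $J_0$ to a twist and replace $\cL$ by its twist. Lift $\iota_0$ to an
$R$-linear map $\iota$ with $\iota(1)=1$ and $\ep\iota=\ep$. Since $\m t=0$,
there are normalized cochains $a$, $b$, $c$ such that
\begin{eqnarray*}
\iota(x)\iota(y)-\iota(xy)&=&t\,a(\bar x,\bar y),\\
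\De\iota(x)-(\iota\ot\iota)\De(x)&=&t\,b(\bar x),\\
\Phi_{\cL}-\iota^{\ot 3}(\Phi_{\cH})&=&t\,c .
\end{eqnarray*}
We check (\ref{cocycle}), omitting bars. Expanding $\iota(x)\iota(y)\iota(z)$ in
two ways gives $da=0$. Expanding $\De(\iota(x)\iota(y))$ in two ways gives
$$
b(xy)+\De a(x,y)=a(x_1,y_1)\ot x_2y_2+x_1y_1\ot a(x_2,y_2)
+\De(x)b(y)+b(x)\De(y),
$$
that is, $\partial a+db=0$. Next apply $\iota^{\ot 3}$ to (\ref{qco}) in $\cH$,
and subtract the result from (\ref{qco}) for $\iota(x)$ in $\cL$. No terms in $a$
occur, since $\overline\Phi=1$ and $a$ is normalized. We obtain
$$
x_1\ot b(x_2)+(1\ot\De)b(x)+\De^3(x)c=b(x_1)\ot x_2+(\De\ot 1)b(x)+c\De^3(x),
$$
that is, $\partial b+dc=0$. In the same way (\ref{pent}) gives $\partial c=0$.

Replacing $\iota$ by $\iota+tf$ adds $(df,-\partial f,0)$ to $(a,b,c)$. Twisting
$\cL$ by $1+tg$ adds $(0,-dg,\partial g)$. So we may change $(a,b,c)$ by any
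coboundary (\ref{cobound}). By Lemma \ref{H3}, we can make it equal to
$(0,0,\lambda\gamma)$.
\end{proof}

\section{A Sufficient Condition for the Existence of a Morphism}

In this section we attach a scalar to each deformation, and show that it detects
the number $\lambda$ in Proposition \ref{step}.

\subsection{The dimension of the adjoint module}
An {\em adjoint triple} for a deformation or a target consists of a module $\cV$
lifting $\g$, and module maps
$$\ev\colon\cV\ot\cV\to R,\qquad \co\colon R\to\cV\ot\cV$$
lifting $B$ and $C$. We regard $\co$ as an element of $\cV\ot\cV$. Note that
$\ev(\co)$ is a unit, since it reduces to $\dim\g$.

\begin{lemma}\label{triple}
Every deformation $\cH$ has an adjoint triple. The module $\cV$ is unique up to
isomorphism, $\End_{\cH}(\cV)=R$, and $\ev$ and $\co$ are unique up to scalars.
\end{lemma}

\begin{proof}
We have $\coh^1(G_r,\g\ot\g)=0$ and $(\g\ot\g)^{G_r}=kC$. By Lemma \ref{homs},
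it is therefore enough to lift the module $\g$. Consider a small extension, and
suppose that an adjoint triple exists modulo $t$. Lift the action to an
$R$-linear map $\pi\colon\cH\to\End_R(\cV)$ with $\pi(1)=1$, and lift $\ev$ and
$\co$ linearly. The difference $\pi(x)\pi(y)-\pi(xy)$ is $t$ times a Hochschild
two-cocycle of $H$ with values in $\End_k(\g)$. We may alter this cocycle by any
coboundary by changing $\pi$. By Lemma \ref{vanish},
$\coh^2(G_r,\End_k(\g))=\coh^2(G_r,k)\ot{\rm id}$. So we may assume that
$$\pi(x)\pi(y)-\pi(xy)=t\,\omega(x_1,y_1)\,\overline\pi(x_2y_2)$$
for a two-cocycle $\omega\colon H\ot H\to k$. It remains to show that $\omega$ is
a coboundary.

Put $\pi_2=(\pi\ot\pi)\De$. Since $H$ is cocommutative,
\begin{equation}\label{two}
\pi_2(x)\pi_2(y)-\pi_2(xy)=2t\,\omega(x_1,y_1)\,\overline\pi_2(x_2y_2).
\end{equation}
Define $f\colon H\to k$ by $\ev(\pi_2(x)\co)=\ev(\co)(\ep(x)+tf(x))$. Both
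$\ev\circ(\pi_2(x)-\ep(x))$ and $(\pi_2(y)-\ep(y))\co$ are divisible by $t$, so
their composite is zero. This means that
$$
\ev(\pi_2(x)\pi_2(y)\co)=\ev(\co)\big(\ep(xy)+t\ep(x)f(y)+tf(x)\ep(y)\big).
$$
Comparing with (\ref{two}), we find that
$2\omega(x,y)=\ep(x)f(y)-f(xy)+f(x)\ep(y)$.
\end{proof}

Given an adjoint triple, the map $(1\ot\ev)\,\Phi\,(\co\ot 1)$ is an endomorphism
of $\cV$ that reduces to the identity. For a deformation it is thus a scalar
$s\in 1+\m$.

\begin{defn}
The {\em dimension} of $\cH$ is $\delta(\cH)=s^{-1}\ev(\co)\in\dim\g+\m$.
\end{defn}

This does not depend on the triple. It commutes with base change. It is defined
in terms of the monoidal category of modules, and so is unchanged by twisting.

We define $\delta(U_q)$ by the same formula, as follows. Over $W[[v-1]]$ let $\cV$
be the Weyl module of highest weight $\theta$. Its reduction is simple, so the
canonical map $\cV\to\cV^*$ is an isomorphism. This gives an adjoint triple with
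$s=1$, which we transport to $U_q$ and to its twists. The scalar $\ev(\co)$ is the
quantum dimension of $\cV$ up to sign, and the sign is positive, as we see at
$v=1$. Hence
$$
\delta(U_q)=\dim\g+\sum_{\alpha>0}\big(q^{(\alpha,2\rho)}+q^{-(\alpha,2\rho)}-2\big)
=D(q+q^{-1}-2)
$$
for a polynomial $D\in\mathbb Z[z]$. Since $q^n+q^{-n}-2$ is a polynomial in
$z=q+q^{-1}-2$ with lowest term $n^2z$, we have $D(0)=\dim\g$ and
$$
D'(0)=\sum_{\alpha>0}(\alpha,2\rho)^2=2h^\vee(\theta,\theta)(\rho,\rho)
=\frac{(h^\vee)^2(\theta,\theta)^2\dim\g}{12}.
$$
The last equality is the formula of Freudenthal and de Vries. This number is prime
to $p$, so Hensel's lemma justifies the following definition.

\begin{defn}
The {\em parameter} of $\cH$ is the unique $z(\cH)\in\m$ such that
$D(z(\cH))=\delta(\cH)$.
\end{defn}

Restricting the triple from $U_\zeta$ to $\uu$, we see that
$z(\uu)=\zeta+\zeta^{-1}-2$.

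\subsection{Existence of morphisms}
From now on, a target is either a deformation of $H$ or a twist of some $U_q$.

\begin{lemma}\label{vary}
Let $R\to R/tR$ be a small extension, and let $\iota\colon\cH\to\cL$ be an algebra
map that reduces to the inclusion and preserves $\ep$ and $\De$. If
$\Phi_{\cL}=\iota^{\ot 3}(\Phi_{\cH})+t\lambda\gamma$, then
$$\delta(\cL)=\delta(\cH)-\tfrac12\,t\lambda\dim\g .$$
\end{lemma}

\begin{proof}
An adjoint triple for $\cL$ restricts to one for $\cH$, with the same value of
$\ev(\co)$. The two scalars $s$ differ by $t\lambda$ times the operator
$(1\ot B)\,\gamma\,(C\ot 1)$ on $\g$. By invariance of $B$ and antisymmetry of
$\gamma$, this operator is
$$
-\sum_{i,j}\ad\xi_i\,\ad\xi_j\,\ad[\xi^i,\xi^j]
=-\frac12\sum_{i,j}\ad[\xi_i,\xi_j]\,\ad[\xi^i,\xi^j].
$$
Since the Casimir operator is the identity,
$\sum[\xi_i,\xi_j]\ot[\xi^i,\xi^j]=-C$. So the operator is $\frac12$, and the
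formula follows.
\end{proof}

\begin{thm}\label{compare}
Let $\cH$ be a deformation and $\cL$ a target over a coefficient ring $R$. If
$\delta(\cH)=\delta(\cL)$, then there is a morphism $\cH\to\cL^J$ for some twist
$J$. In particular, two deformations are equivalent if and only if they have the
same parameter.
\end{thm}

\begin{proof}
Write $R$ as the limit of a tower of small extensions. Over $k$, take $J=1$ and
the inclusion. At each stage apply Proposition \ref{step}. By Lemma \ref{vary} we
have $\lambda=0$, so the lifted map is again a morphism. The maps and twists
obtained are compatible, and we pass to the limit.
\end{proof}

\section{The Universal Deformation Ring}

Let $\Psi\in\mathbb Z[z]$ be the minimal polynomial of $\zeta+\zeta^{-1}-2$. It is
Eisenstein at $p$, of degree $e=(p-1)p^{r-1}/2$, and
\begin{equation*}
\varphi_\ell(v)=v^e\,\Psi(v+v^{-1}-2).
\end{equation*}
The ring $A=W[z]/(\Psi)=W[\zeta+\zeta^{-1}]$ is a discrete valuation ring with
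uniformizer $z$.

\subsection{The cyclotomic equation}

\begin{prop}\label{cyclo}
Let $\cH$ be a deformation over $R$, and let $q\in 1+\m$. If there is an
$R$-algebra map $\iota\colon\cH\to U_q$ reducing to the inclusion, then
$\varphi_\ell(q)=0$.
\end{prop}

\begin{proof}
Put $t=\varphi_\ell(q)\in\m$, and suppose that $t\neq 0$. Choose $n$ with
$t\notin\m^n$. After dividing by $\m t+\m^n$, we may assume that $R\to R/tR$ is a
small extension.

Over $R/tR$ we have the module of (Q1). Lift its matrix coefficients to $O_R$.
This gives an $R$-linear map $\pi$ from $U_q$ to a matrix algebra over $R$, with
$$\pi(y)\pi(y')-\pi(yy')=t\,\omega(\bar y,\bar y')$$
for a bilinear map $\omega$ on $k[G]^*$. Let $E=E_i$ belong to a short simple root,
and put $m=\ell/p$. We compute $\omega(\overline{E^{(m)}},\overline{E^{(\ell-m)}})$
in two ways.

First take $y=E^{(m)}$ and $y'=E^{(\ell-m)}$. By (Q1), $\pi(y)$ and $\pi(y')$ are
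divisible by $t$, so their product is zero. On the other hand,
$yy'=\genfrac{[}{]}{0pt}{}{\ell}{m}_qE^{(\ell)}$. The Gaussian binomial coefficient
$\genfrac{[}{]}{0pt}{}{\ell}{m}_v$ is divisible by $\varphi_\ell(v)$ in
$\mathbb Z[v^{\pm 1}]$. At $v=1$ the quotient takes the value $\binom{\ell}{m}/p$,
which is prime to $p$. Hence $\omega(\bar y,\bar y')$ is a nonzero multiple of the
action of $\overline{E^{(\ell)}}$ on $\g^{(r)}$. This is the action of a root vector
on $\g$, and so is nonzero.

Second, $\bar y$ and $\bar y'$ lie in $H$. Choose lifts $x,x'\in\ker\ep\subseteq\cH$.
Modulo $t$, the map $\pi\iota$ defines an $\cH$-module that lifts the trivial
$H$-module $\g^{(r)}$. Since $\coh^1(G_r,k)=0$, this module is trivial by
Lemma \ref{homs}. Thus $\pi\iota(u)=\ep(u)+tf(\bar u)$ for all $u\in\cH$, where $f$
is a linear map on $H$. It follows that
$$
t\,\omega(\bar y,\bar y')=\pi\iota(x)\,\pi\iota(x')-\pi\iota(xx')
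=-tf(\bar y\bar y').
$$
But $\bar y\bar y'=\binom{\ell}{m}\overline{E^{(\ell)}}=0$. So
$\omega(\bar y,\bar y')=0$, a contradiction.
\end{proof}

\subsection{Classification of deformations}

\begin{thm}\label{main}
For every coefficient ring $R$, the map $\cH\mapsto z(\cH)$ is a bijection from the
set of equivalence classes of deformations of $\Dist(G_r)$ over $R$ to the set of
roots of $\Psi$ in $R$. There is a deformation $\cH_A$ over
$A=W[\zeta+\zeta^{-1}]$ such that every deformation over $R$ is equivalent to the
base change of $\cH_A$ along a unique $W$-algebra map $A\to R$. Over $W[\zeta]$, the
deformation $\cH_A$ becomes equivalent to the small quantum group $\uu$.
\end{thm}

\begin{proof}
The map is injective by Theorem \ref{compare}. Let $\cH$ be a deformation with
parameter $z$, and put
$$R'=R[q]/(q^2-(2+z)q+1).$$
This is a coefficient ring, free of rank two over $R$, in which $q\equiv 1$ modulo
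the maximal ideal and $z=q+q^{-1}-2$. Thus $\delta(\cH\ot R')=\delta(U_q)$. By
Theorem \ref{compare} and Proposition \ref{cyclo}, $\varphi_\ell(q)=0$. Therefore
$\Psi(z)=0$.

It remains to construct a deformation $\cH_A$ with parameter $z\in A$. All the
other assertions then follow from Theorem \ref{compare}, since the roots of $\Psi$
in $R$ correspond to the $W$-algebra maps $A\to R$. Put $A_n=A/(z^n)$ and
$A_n'=W[\zeta]/(z^n)=A_n\oplus A_n\zeta$. We construct compatible deformations
$\cH_n$ over $A_n$ with parameter $z$, starting from $\cH_1=H$.

Suppose that $\cH_n$ is given, and put $t=z^n\in A_{n+1}$. By Theorem \ref{compare},
$\cH_n\ot A_n'$ is isomorphic to a twist of $\uu\ot A_n'$. Lifting the twist, we see
that $\cH_n\ot A_n'$ lifts to a deformation over $A_{n+1}'$. Choose a basis of
$\cH_n$, and write the quasi-bialgebra axioms as a system of polynomial equations
$F=0$ in the structure constants. Let $\sigma$ be any lift to $A_{n+1}$ of the
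structure constants of $\cH_n$. We have shown that there is a solution of the form
$\sigma+t(\eta_0+\zeta\eta_1)$, where $\eta_0$ and $\eta_1$ are vectors over $k$.
Since $zt=0$, this says that
$$
F(\sigma)+t\,dF_{\bar\sigma}(\eta_0)+t\zeta\,dF_{\bar\sigma}(\eta_1)=0 .
$$
Taking the coefficient of $1$ in the basis $1,\zeta$, we get $F(\sigma+t\eta_0)=0$.
So $\cH_n$ lifts to $A_{n+1}$.

The parameter of this lift agrees with $z$ modulo $t$. Since $d\gamma=0$ and
$\partial\gamma=0$, replacing $\Phi$ by $\Phi+t\lambda\gamma$ gives another lift. By
Lemma \ref{vary}, we can choose $\lambda$ so that its parameter is exactly $z$. Let
$\cH_{n+1}$ be this lift, and put $\cH_A=\varprojlim\cH_n$.
\end{proof}

\section{Applications to Lifts of Frobenius Kernels}

\subsection{Hopf algebra lifts}
We first specialize Theorem \ref{main} to discrete valuation rings.

\begin{cor}\label{lifts}
Let $R$ be a complete discrete valuation ring of characteristic zero with residue
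field $k$.
\begin{itemize}
\item[(i)] There is a deformation of $\Dist(G_r)$ over $R$ if and only if $R$ contains
$\zeta+\zeta^{-1}$ for a primitive $p^r$th root of unity $\zeta$. In that case there
are exactly $(p-1)p^{r-1}/2$ equivalence classes of deformations.
\item[(ii)] If $R$ contains a primitive $p^r$th root of unity, then every deformation
is isomorphic to a twist $\uu_q^J$, where $q$ is a primitive $p^r$th root of unity,
unique up to inversion.
\item[(iii)] Under the same assumption, every Hopf algebra over $R$, free of finite
rank, with reduction $k[G_r]$ is a cocycle deformation of some $\uu_q^*$.
\end{itemize}
\end{cor}

\begin{proof}
The polynomial $\Psi$ has $e$ distinct roots $q+q^{-1}-2$, and each of them generates
the same extension of $W$. This gives (i), and (ii) follows since
$z(\uu_q)=q+q^{-1}-2$. For (iii), apply (ii) to the dual Hopf algebra. Both
associators are trivial, so the equation $\Phi^J=1$ says that $J$ is a two-cocycle
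on $\uu_q^*$.
\end{proof}

\begin{cor}\label{equal}
Let $R$ be a coefficient ring with $pR=0$. The equivalence classes of deformations of
$\Dist(G_r)$ over $R$ correspond to the elements $z\in R$ with $z^e=0$. If $R$ is
reduced, then every deformation is isomorphic to a twist of $\Dist(G_r)\ot R$.
\end{cor}

\begin{proof}
We have $\Psi\equiv z^e$ modulo $p$.
\end{proof}

The next proposition shows that it was necessary to allow nontrivial associators in
Theorem \ref{main}.

\begin{prop}
If $\cH$ is a deformation with $\Phi=1$, then $z(\cH)\in\m^2+pR$. In particular, the
universal deformation $\cH_A$ is not equivalent to a Hopf algebra.
\end{prop}

\begin{proof}
It suffices to show that $z(\cH)=0$ when $R=k[t]/(t^2)$. Apply the proof of
Proposition \ref{step} with $\cL=H\ot R$. The cocycle obtained has $c=0$, so it is a
coboundary by Lemma \ref{H3}. Thus $\cH$ is equivalent to $H\ot R$. For the last
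statement, note that $z\notin(z^2,p)$ in $A$, since $e\geq 2$.
\end{proof}

\subsection{Quasitriangular deformations}
A {\em quasitriangular} deformation or target is one equipped with an element $\cR$ of
its second tensor power such that $\overline\cR=1$, $\cR\De(x)=\De^{\rm op}(x)\cR$, and
\begin{eqnarray*}
(\De\ot 1)\cR&=&\Phi_{312}\,\cR_{13}\,\Phi_{132}^{-1}\,\cR_{23}\,\Phi,\\
(1\ot\De)\cR&=&\Phi_{231}^{-1}\,\cR_{13}\,\Phi_{213}\,\cR_{12}\,\Phi^{-1}.
\end{eqnarray*}
Twisting replaces $\cR$ by $J_{21}\cR J^{-1}$, and morphisms are now required to
preserve $\cR$. Let $\tau$ be the flip. For an adjoint triple,
$\ev\circ\tau\cR=\kappa\ev$ for a scalar $\kappa\in 1+\m$, which is invariant under
twisting and commutes with base change.

The target $U_q$ is quasitriangular \cite[24.1.6 and Ch.\ 32]{L3}. Its $R$-matrix is
the product of the quasi-$R$-matrix and a diagonal factor $q^{\pm(\lambda,\mu)}$. The
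latter is defined because $p\nmid|X/Q|$. The square of $\tau\cR$ acts on the invariants
in $\cV\ot\cV$ by $q^{\pm 2N}$, where
$$N=(\theta,\theta+2\rho)=h^\vee(\theta,\theta).$$
Replacing $\cR$ by $\cR_{21}^{-1}$ if necessary, we therefore have $\kappa(U_q)=q^{-N}$.

For $q=\zeta$, the $R$-matrix lies in $\uu\ot\uu$. Indeed, the diagonal factor is a
function on $(X/\ell X)^2$, and so lies in the span of tensor products of monomials in
the $K_i$. In the expansion of the quasi-$R$-matrix in divided powers of root vectors
\cite[Thm.\ 8.3.9]{CP}, an exponent $n$ contributes a quantum factorial $[n]!$ to the
coefficient. Hence only exponents less than $\ell$ occur. So $\cR$ is an integral element
of $\uu_K\ot\uu_K$. We regard $\uu$ as quasitriangular in this way.

\begin{thm}\label{braided}
Every quasitriangular deformation of $\Dist(G_r)$ over a coefficient ring $R$ is
equivalent to $\uu_q$ for a unique root $q$ of $\varphi_\ell$ in $R$. That is, the small
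quantum group over $W[\zeta]$ is the universal quasitriangular deformation.
\end{thm}

\begin{proof}
Let $\cH$ be a quasitriangular deformation, and let $\cL$ be a quasitriangular target with
$\kappa(\cL)=\kappa(\cH)$. We claim that there is a morphism $\cH\to\cL^J$ preserving
$\cR$, for some twist $J$. As before, it is enough to lift such a morphism along a small
extension. Choose $\iota$ and $J$ as in Proposition \ref{step}, and write
$$\cR_{\cL^J}=(\iota\ot\iota)(\cR_{\cH})+tw\qquad(w\in L_2).$$
Comparing the first hexagon identity in $\cH$ and in $\cL^J$, and using (\ref{almost}),
we get
$$
(\De\ot 1)w-w_{13}-w_{23}=\lambda(\gamma_{312}-\gamma_{132}+\gamma)=3\lambda\gamma .
$$
The left side is symmetric in the first two factors, and the right side is antisymmetric.
Hence $\lambda=0$, and $w$ is primitive in its first factor. By the second hexagon identity
it is also primitive in its second factor, so $w\in\g\ot\g$. The identity
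$\cR\De=\De^{\rm op}\cR$ shows that $w$ commutes with $\De(H)$. By (\ref{list}), $w=\mu C$
for some $\mu\in k$. Now $C$ acts on $\g\ot\g$, and $B\circ\tau C=-B$. Therefore
$\kappa(\cL)=\kappa(\cH)-t\mu$, so that $\mu=0$. This proves the claim.

Since $N$ is prime to $p$, there is a unique $q\in 1+\m$ with $\kappa(\cH)=q^{-N}$. The
claim for $\cL=U_q$, together with Proposition \ref{cyclo}, shows that $\varphi_\ell(q)=0$.
The claim for $\cL=\uu_q$ then shows that $\cH$ is equivalent to $\uu_q$. The root $q$ is
unique because $\kappa(\uu_q)=q^{-N}$.
\end{proof}

\end{document}
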